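\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage}
\theoremstyle{plain}
\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem*{notationx}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Memory loss for time-dependent contact flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{memory loss, nonautonomous flows, contact maps, light rays, Fermi acceleration}

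\begin{abstract}
We prove that light rays in any dispersing time-dependent medium on a closed manifold lose memory exponentially fast. This follows from a necessary and sufficient condition for exponential loss of memory, valid for all uniformly hyperbolic sequences of $C^2$ contact maps, in every dimension and with no assumption of slow variation, stationarity or invariant volume. In a periodic medium, either all rays have bounded energy or almost every ray gains energy exponentially.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the evolution of probability distributions under flows whose vector fields change with time. We ask how fast such a flow forgets the distribution from which it was started.

Ott, Stenlund and Young \cite{OSY} put forward the view that chaotic systems should forget at an exponential rate whether or not their driving is stationary. They confirmed it for expanding maps and for slowly varying piecewise expanding maps. Results of the same kind followed for Anosov diffeomorphisms \cite{St} and for collision maps of billiards with moving scatterers \cite{SYZ,DL}. Invertible maps preserve the $L^1$ distance between densities, so in these later works, and here, distributions are compared by integrating regular observables. In all of these systems every direction in phase space is either stretched or contracted.

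A hyperbolic flow has one more direction, and it is the source of the difficulty. Even for a fixed geodesic flow in negative curvature, exponential mixing required the work of Chernov, Dolgopyat and Liverani \cite{Ch,Do,Li}. Their arguments use the fact that the extra direction is smooth and that the dynamics acts on it by translations. When the vector field depends on time, this structure disappears. What remains is a H\"older line field, along which distances may grow or shrink exponentially, and in general no volume is preserved. The following model shows that the situation is a natural one.

\begin{example}\label{ex:light}
{\bfseries Light in a changing medium.} Let $g_t$, $t\in\R$, be Riemannian metrics on a closed manifold $Q$. A light ray moves according to the Hamiltonian $|p|_{g_t}$. Its speed is always $1$, but its energy $|p|_{g_t}$ changes by the Doppler effect. Since the Hamiltonian is homogeneous, position and direction evolve independently of the energy, and they define a time-dependent flow on the cosphere bundle $S^*Q$. This flow sends wave fronts to wave fronts, that is, it preserves the contact structure. It compresses volume wherever energy is gained. When the medium defocuses neighboring rays, the model is a smooth, continuous-time counterpart of the Lorentz gas with moving scatterers that motivated \cite{OSY}.
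\end{example}

We prove that every such dispersing medium loses memory exponentially fast (Theorem~\ref{mt:light}). Apart from uniform bounds on $g_t$, the only hypothesis is an explicit curvature inequality. It holds in particular for all slowly varying metrics of negative curvature. Behind this is a general result (Theorem~\ref{mt:main}): a uniformly hyperbolic sequence of contact maps loses memory exponentially if and only if the images of any two unstable disks come close to each other. The maps need not be near one another, or near any autonomous system. We also treat slow driving through arbitrary contact Anosov flows (Theorem~\ref{mt:slow}), and we obtain a dichotomy for the energy of light in periodic media (Theorem~\ref{mt:periodic}). Hard scatterers, and perturbations that destroy the contact structure, are not covered.

The closest earlier result is that of Tsujii and Zhang \cite{TZ}. They prove exponential convergence to equilibrium for the iterates of any single diffeomorphism sufficiently close, in a high order of smoothness, to the time-one map of a generic volume-preserving Anosov flow in dimension three. Their class of maps is different from ours, and their theorem is autonomous and perturbative. We know of no earlier proof of exponential memory loss for time-dependent flows of Anosov type, apart from cases that reduce to an autonomous system.

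Several of our tools have known sources. Rescaling a contact flow to the Heisenberg group, and gaining from the uncertainty principle there, is in the spirit of \cite{Ts,NZ}. Our main estimate has the form of the asymptotic strong Feller inequality of Hairer and Mattingly, and we combine it with coupling much as they do \cite{HM}. The new ingredient is the norm. It is a Besov norm at the conformally invariant exponent, of a type familiar in quasiconformal geometry \cite{BoP}, and it is insensitive to stretching in the extra direction, however strong.

\begin{notationx}
Given maps $f_n$, $n\in\Z$:
\begin{enumerate}
\item $F_{j,n}=f_j\circ\cdots\circ f_{n+1}$ is the evolution from time $n$ to time $j\ge n$;
\item $\nu(h)=\int h\,d\nu$, and $\|h\|_{\Lip}=\|h\|_\infty+\Lip(h)$; H\"older norms also include $\|h\|_\infty$.
\end{enumerate}
\end{notationx}

\section{Time-dependent contact maps}\label{s:contact}

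\subsection{Results}

Let $M$ be a closed connected Riemannian manifold of dimension $2d+1\ge3$ with a smooth contact form $\alpha$. Put $\xi=\ker\alpha$ and $m=|\alpha\wedge(d\alpha)^d|/d!$. A \emph{contact map} is a $C^2$ diffeomorphism $f$ with $f^*\alpha=\lambda\alpha$ for some positive function $\lambda$, its \emph{conformal factor}. Its Jacobian with respect to $m$ is $\lambda^{d+1}$.

\begin{definition}
A sequence $(f_n)_{n\in\Z}$ of contact maps is \emph{hyperbolic}, with constants $\Gamma$ and $\theta<1$, if $\|f_n^{\pm1}\|_{C^2}\le\Gamma$ and there are splittings $\xi=E^s_n\oplus E^u_n$ into Lagrangian subspaces for $d\alpha$, making an angle at least $1/\Gamma$, such that $Df_nE^{s,u}_{n-1}=E^{s,u}_n$ and
\[
\|DF_{j,n}|E^s_n\|\le\Gamma\theta^{j-n},\qquad \|DF_{j,n}^{-1}|E^u_j\|\le\Gamma\theta^{j-n}\qquad(j\ge n).
\]
\end{definition}

Nothing is assumed about the direction transverse to $\xi$. As recalled below, $E^u_n$ is tangent to a foliation. A ball in one of its leaves is called an \emph{unstable disk at time $n$}.

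\begin{definition}
The sequence is \emph{$(\varepsilon,T)$-linking} if for every $n$ and all unstable disks $W,W'$ of radius $1$ at time $n$ there is $j\in[n,n+T]$ with $\dist(F_{j,n}W,F_{j,n}W')<\varepsilon$. It is \emph{linking} if for every $\varepsilon>0$ this holds for some $T$.
\end{definition}

The memory retained after $k$ steps is
\[
\Theta(k)=\sup\Big\{\Big|\int\varphi\cdot\psi\circ F_{n+k,n}\,dm\Big| : n\in\Z,\ \|\varphi\|_{\Lip}\le 1,\ \|\psi\|_{\Lip}\le1,\ \int\varphi\,dm=0\Big\},
\]
where $\varphi$ stands for the difference of two initial densities.

\begin{mtheorem}\label{mt:main}
For a hyperbolic sequence of contact maps the following are equivalent:
\begin{enumerate}[\rm(a)]
\item the sequence is linking;
\item $\Theta(k)\to0$;
\item $\Theta(k)\le C\Lambda^k$ for some $C$ and some $\Lambda<1$.
\end{enumerate}
Moreover, there is $\varepsilon_0=\varepsilon_0(\Gamma,\theta)>0$ such that {\rm(c)} holds whenever the sequence is $(\varepsilon_0,T)$-linking, with $C$ and $\Lambda$ depending only on $\Gamma$, $\theta$ and $T$.
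\end{mtheorem}

The last assertion is a finite-time criterion. It yields the counterpart of the local and global theorems of \cite{OSY}.

\begin{mtheorem}\label{mt:slow}
Let $\mathcal K$ be a $C^1$-compact set of contact maps, each of which is hyperbolic and linking as a constant sequence. For every $\Gamma$ there are $\delta>0$, $C$ and $\Lambda<1$ such that $\Theta(k)\le C\Lambda^k$ for every sequence of contact maps with
\[
\|f_n^{\pm1}\|_{C^2}\le\Gamma,\qquad d_{C^1}(f_n,\mathcal K)<\delta,\qquad d_{C^1}(f_n,f_{n+1})<\delta\qquad(n\in\Z).
\]
\end{mtheorem}

\begin{remark}
Contact Anosov flows are mixing, so their time-one maps satisfy (b). Hence $\mathcal K$ may be any compact family of time-one maps of smooth Anosov Reeb flows for $\xi$. For one such map, (c) is Liverani's theorem \cite{Li}. See \cite{Ts,NZ} for refinements, \cite{Wu} for other equilibrium states, and \cite{Do2} for autonomous perturbations of geodesic flows on surfaces.
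\end{remark}

\begin{example}
Hyperbolicity does not imply linking. Take a hyperbolic $A\in SL_2(\Z)$ with positive eigenvalues $\mu^{\pm1}$, $\mu>1$, and let $f(q,v)=(A(q+v/|v|),A^{-T}v)$ on $S^*\mathbb T^2$. This is a flat geodesic flow followed by a cotangent lift, so it is a contact map. It resembles the example in \cite{HHU}. Two complementary half-circles of directions are invariant, so memory is never lost.

To see that $f$ is hyperbolic, let $a_k=|(A^{-T})^kv|/|v|$. Use as coordinates on $\xi$ the displacement $y$ along the front and the change of angle $\phi$. Then $Df(y,\phi)=(a_1(y+\phi),a_1^{-2}\phi)$. The slopes $y/\phi=\sum_{k<0}a_k^{-3}$ and $y/\phi=-\sum_{k\ge0}a_k^{-3}$, taken in $\R\cup\{\infty\}$, define continuous, transverse, invariant line fields. Every invariant measure lives on the four tori where $v$ is an eigenvector. There the first field has rate $\mu$ or $\mu^2$, and the second has rate $\mu^{-2}$ or $\mu^{-1}$. Uniform hyperbolicity follows.
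\end{example}

\subsection{Outline of proof}\label{ss:outline}

Unless otherwise indicated, constants in this section depend only on $M$, $\alpha$, $\Gamma$ and $\theta$.

An \emph{adapted frame} at $(n,x)$ consists of an orthonormal basis of $E^u_n(x)$ and the basis of $E^s_n(x)$ dual to it under $d\alpha$. Let $\lambda$ be the conformal factor of $F=F_{n+k,n}$ at $x$. Since $DF$ multiplies $d\alpha|\xi$ by $\lambda$, in adapted frames on $E^s\oplus E^u$ we have
\begin{equation}\label{e:block}
DF|\xi=\sqrt\lambda\,\diag(A^{-T},A),\qquad \lambda^{\pm1/2}\|A^{-1}\|\le C\theta^k .
\end{equation}
The two inequalities restate hyperbolicity. They give $\|A^{-1}\|\le C\theta^k$. They also say that the rate $\lambda$ on $TM/\xi$ dominates $E^s$ and is dominated by $E^u$. The sequence is therefore partially hyperbolic, with strong bundles $E^s$ and $E^u$.

We use the following classical facts \cite{BP,PS,PSW}. Their proofs involve only uniform bounds along orbits, and so apply to sequences. For some $\beta\in(0,1]$, uniformly in $n$:
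\begin{enumerate}[(H1)]
\item $E^s_n$ and $E^u_n$ are $\beta$-H\"older and tangent to invariant foliations with uniformly $C^2$ leaves. Local leaves depend H\"older continuously, in the $C^1$ topology, on the base point.
\item Both foliations are absolutely continuous. For a local holonomy between uniformly transverse $C^2$ disks, the logarithm of the Jacobian is $O(\delta^\beta)$, where $\delta$ is the distance in the Grassmann bundle between the tangent planes at corresponding points. The conditional densities of $m$ on local leaves have uniformly $\beta$-H\"older logarithms.
\item For $x,y$ at bounded distance in one unstable leaf, the limit
\[
\Delta_n(x,y)=\lim_{k\to\infty}\frac{|\det DF_{n,n-k}^{-1}|E^u_n(y)|}{|\det DF_{n,n-k}^{-1}|E^u_n(x)|}
\]
exists, and its logarithm is $\beta$-H\"older in $(x,y)$.
\end{enumerate}

Fix a small $r_0>0$. Let $W_n(x)$ be the unstable disk of radius $2r_0$ about $x$, and let $m^u$ be leaf volume. A \emph{standard measure} at time $n$ is a signed measure $g\,m^u$, where $g$ is a $\beta$-H\"older function on a leaf, supported in some $W_n(x)$. A \emph{regular measure} $\nu$ is an integral of standard measures for which the integral of $\|g\|_{C^\beta}$ is finite; $\|\nu\|$ denotes the infimum of these integrals. By (H2) and a partition of unity, $\|\varphi\,m\|\le C\|\varphi\|_{\Lip}$.

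For $y\in W_n(x)$ put $\pi(x,y)=(r_0-\dist(x,y))_+$, and let $Z_n(y)=\int \pi(x,y)\,dm^u(x)$. Define an averaging operator by
\[
\A_nh(x)=\ell_{n,x}(h)=\int_{W_n(x)}h(y)\,\frac{\pi(x,y)\Delta_n(x,y)}{Z_n(y)}\,dm^u(y).
\]
The $\ell_{n,x}$ are standard measures of bounded norm, and their masses are bounded below. By (H1) and (H3), after decreasing $\beta$,
\begin{equation}\label{e:Alip}
\|\A_nh\|_{C^\beta}\le C\|h\|_{\Lip}.
\end{equation}
Once a measure has been stretched, it hardly distinguishes $h$ from its average:

\begin{lemma}\label{l:replace}
If $\nu$ is regular at time $n$, $j\ge n$, and $h$ is bounded, then
\[
|\nu((\A_jh-h)\circ F_{j,n})|\le C\theta^{\beta(j-n)}\|\nu\|\,\|h\|_\infty .
\]
\end{lemma}

For an observable $\psi$ at time $j$ we write $\psi_n=\psi\circ F_{j,n}$. The heart of the matter is that the unstable averages of $\psi_n$ stay H\"older in \emph{all} directions.

\begin{proposition}\label{p:key}
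There are $\gamma\in(0,\beta]$ and $\theta_1<1$ such that for every hyperbolic sequence with constants $\Gamma,\theta$, every Lipschitz $\psi$ and all $n\le j$,
\[
\|\A_n\psi_n\|_{C^\gamma}\le C\big(\|\psi\|_\infty+\theta_1^{j-n}\Lip(\psi)\big).
\]
\end{proposition}

Thus two pieces of unstable leaf that are merely close have almost the same future statistics, even though they do not lie on the same stable leaves. This is what allows us to couple them. Put $\Psi_n=\A_n\psi_n/\A_n1$.

\begin{lemma}\label{l:couple}
Suppose the sequence is $(\varepsilon,T)$-linking. There is $T'=T'(\varepsilon,T)$ with the following property. If $j'\le j$ and $\|\psi\|_\infty+\theta_1^{j-j'}\Lip(\psi)\le1$, then $\osc\Psi_n\le C\varepsilon^\gamma$ for all $n\le j'-T'$. The constant $C$ does not depend on $\varepsilon$ or $T$.
\end{lemma}

Granting these three statements, we prove the last assertion of Theorem~\ref{mt:main}, and with it (a)$\Rightarrow$(c). Let $\nu$ be regular at time $0$, with $\nu(1)=0$ and $\|\nu\|\le1$. Put $\eta=\gamma/2$ and
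\[
e_k=\sup\{|\nu(\psi\circ F_{k,0})|:\|\psi\|_{C^\eta}\le1\}\le C.
\]
By mollification, such a $\psi$ can be written, for any $i_0\ge1$, as $\psi^0+\sum_{i>i_0}\psi^i$, where
\[
\|\psi^0\|_\infty+2^{-i_0}\Lip(\psi^0)\le C,\qquad \|\psi^i\|_\infty+2^{-i}\Lip(\psi^i)\le C2^{-\eta i}.
\]
Choose an integer $L$ with $\theta_1^L\le\frac12$. If $Li\le k$, pull $\psi^i$ back by $Li$ steps and replace it by its unstable average. Lemma~\ref{l:replace} and Proposition~\ref{p:key} give
\[
|\nu(\psi^i\circ F_{k,0})|\le C_12^{-\eta i}\big(e_{k-Li}+\theta^{\beta(k-Li)}\big).
\]
If $Li>k$ we use the trivial bound $C2^{-\eta i}$. Fix $i_0$ so that $C_1\sum_{i>i_0}2^{-\eta i/2}\le\frac14$.

Next pull $\psi^0$ back by $k_0=Li_0+T'$ steps, to time $n=k-k_0$. By Lemma~\ref{l:couple} there is a bounded constant $b$ for which $\A_n(\psi^0_n-b)$ has sup norm at most $C\varepsilon^\gamma$ and $C^\gamma$ norm at most $C$. Its $C^\eta$ norm is then at most $C\varepsilon^{\eta}$. We choose $\varepsilon=\varepsilon_0$ to make this at most $\frac14$. As $\nu(1)=0$, we get $|\nu(\psi^0\circ F_{k,0})|\le\frac14e_{k-k_0}+C\theta^{\beta(k-k_0)}$ for $k\ge k_0$.

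Finally take $\Lambda\in[\theta^\beta,1)$ with $\Lambda^{-L}\le2^{\eta/2}$ and $\Lambda^{-k_0}\le2$. Summing the estimates,
\[
\Lambda^{-k}e_k\le\tfrac34\max_{l<k}\Lambda^{-l}e_l+C\qquad(k\ge k_0).
\]
So $\Lambda^{-k}e_k$ is bounded. The initial time played no role, and we have shown that
\begin{equation}\label{e:regular}
|\nu(\psi\circ F_{n+k,n})|\le C\Lambda^k\|\nu\|\,\|\psi\|_{\Lip}
\end{equation}
for every regular $\nu$ at time $n$ with $\nu(1)=0$. Taking $\nu=\varphi\,m$ gives (c). \hfill$\blacksquare$

\subsection{Details of proof}\label{ss:details}

We deal first with the two lemmas, which use nothing about the contact structure beyond Proposition~\ref{p:key}.

\begin{proof}[Proof of Lemma~\ref{l:replace}]
We may take $\nu=g\,m^u$. Write $x',y'$ for the preimages of $x,y$ under $F=F_{j,n}$, and let $J(y)=|\det DF^{-1}|E^u_j(y)|$. Then $F_*\nu$ has density $g(y')J(y)$. By Fubini's theorem, $F_*\nu(\A_jh)=\int h\tilde g\,dm^u$, where $\tilde g(y)$ is the average over $x$, with the probability density $\pi(x,y)/Z_j(y)$, of
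\[
\Delta_j(x,y)g(x')J(x)=\Delta_n(x',y')g(x')J(y)=\big(g(y')+O(\theta^{\beta(j-n)}\|g\|_{C^\beta})\big)J(y).
\]
The error vanishes unless $y'$ is within a bounded leaf distance of the support of $g$. The integral of $J$ over such $y$ is bounded.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:couple}]
Let $\bar\ell_{n,x}$ be $\ell_{n,x}$ normalized, so that $\Psi_n(x)=\bar\ell_{n,x}(\psi_n)$. For $n\le j'$ we have $\|\Psi_n\|_{C^\gamma}\le C$.

Fix $x,x'$. The densities of $\bar\ell_{n,x}$ and $\bar\ell_{n,x'}$ are bounded below on the disks of radius $r_0/2$ about these points. After a fixed large number $k_1$ of steps, the images of the disks of radius $r_0/4$ contain disks of radius $1$. Hence at some time $k\in[n+k_1,n+k_1+T]$ these images contain points $y,y'$ with $\dist(y,y')<\varepsilon$. Since $k_1$ is large, $W_k(y)$ and $W_k(y')$ lie in the images of the disks of radius $r_0/2$. It follows that for some $\kappa=\kappa(T)\in(0,1)$,
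\[
(F_{k,n})_*\bar\ell_{n,x}=\kappa\bar\ell_{k,y}+\nu,\qquad (F_{k,n})_*\bar\ell_{n,x'}=\kappa\bar\ell_{k,y'}+\nu',
\]
where $\nu,\nu'\ge0$ have mass $1-\kappa$ and norm at most $C(T)$.

Let $k\le l\le j'$. The integrals of $\psi_k$ against the matched parts differ by at most $C\kappa\varepsilon^\gamma$. Apply Lemma~\ref{l:replace} at time $l$ to $h=\psi_l$ and to $h=1$. It shows that $\nu(\psi_k)$ and $\nu'(\psi_k)$ lie within $C(T)\theta^{\beta(l-k)}$ of the interval $(1-\kappa)[\inf\Psi_l,\sup\Psi_l]$. So for $T_1=T_1(\varepsilon,T)$ large and $n+T_1\le j'$,
\[
\osc\Psi_n\le(1-\kappa)\osc\Psi_{n+T_1}+C\kappa\varepsilon^\gamma .
\]
Iterate this, using $\osc\Psi_l\le2$.
\end{proof}

\medskip\noindent{\bfseries The local model.}
Let $H=\R^d\times\R^d\times\R$, with points $z=(s,u,t)$, Euclidean norm $|z|$, and product
\[
(s,u,t)(s',u',t')=(s+s',\,u+u',\,t+t'+s\cdot u').
\]
The form $\alpha_0=dt-s\cdot du$ is invariant under left translations and under the maps $L_A(s,u,t)=(A^{-T}s,Au,t)$. The dilation $D_\rho(s,u,t)=(\rho s,\rho u,\rho^2t)$ multiplies it by $\rho^2$.

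For each $(n,x)$ choose a chart $\chi_x=\chi_{n,x}$, defined on a fixed ball in $H$, such that $\chi_x(0)=x$, $\chi_x^*\alpha=\alpha_0$, and $D\chi_x(0)$ sends the coordinate frame $(\partial_s,\partial_u)$ to an adapted frame. Such charts are obtained from a finite Darboux atlas by composing with left translations and with the $\alpha_0$-preserving lifts of linear symplectic maps. They can be taken Borel in $x$ and uniformly smooth, together with their inverses. Each pulls $m$ back to Lebesgue measure.

For a bounded function $\psi$ and $\rho>0$, let $\psi_{x,\rho}=\psi\circ\chi_x\circ D_\rho$, extended by zero, and put
\[
\langle\psi,G\rangle_{x,\rho}=\int_H\psi_{x,\rho}\,G\,dz .
\]
Let $\|\psi\|_s$ be $\|\psi\|_\infty$ plus the $\beta$-H\"older constant of $\psi$ along local stable leaves. The time $n$ is suppressed in this notation.

We use two large radii, $R=\rho^{-\sigma}$ and $R_1=\rho^{-\sqrt\sigma}$, where $\sigma\le1/9$. Our test functions $G$ will be Schwartz functions from a bounded set, or their left translates by elements $w$ with $|w|\le10R$. They may therefore be cut off at $|z|=R_1$ with an error $O(1/R)$ in $L^1$. Every error below is a sum of terms $O(1/R)$ and $O(\rho^\beta R_1^{C_d})$, with $C_d$ depending only on $d$. Fix $\sigma=\sigma(d,\beta)$ so small that all of these are $O(\rho^\sigma)$, and write
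\[
X\approx Y\quad\text{if}\quad|X-Y|\le C\rho^\sigma\|\psi\|_s .
\]
Here $C$ may depend on the bounded set of test functions, but $\sigma$ does not. Such statements need proof only for small $\rho$.

\begin{lemma}\label{l:blowup}
Let $\Phi$ be a $C^2$ map near $0\in H$ with $\Phi(0)=0$ and $\Phi^*\alpha_0=\lambda\alpha_0$, $\lambda>0$. Suppose that on the $(s,u)$-plane $D\Phi(0)$ is within $\delta$ of $\sqrt{\lambda(0)}\diag(A^{-T},A)$, and put $\rho'=\sqrt{\lambda(0)}\,\rho$. Then $D_{\rho'}^{-1}\Phi D_\rho$ is within $O((\delta+\rho)R_1^3)$ of $L_A$ in the $C^1$ norm on $\{|z|\le R_1\}$. The implied constant depends on $\|\Phi\|_{C^2}$, $1/\lambda(0)$ and $\|A^{\pm1}\|$.
\end{lemma}

\begin{proof}
Write $(S,U,T)$ for the rescaled map. By Taylor's formula the derivative of $(S,U)$ is within $O(\delta+\rho R_1)$ of that of $(A^{-T}s,Au)$. The contact condition reads
\[
dT=S\cdot dU+\frac{\lambda(D_\rho z)}{\lambda(0)}(dt-s\cdot du).
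\]
Hence $dT=dt+O((\delta+\rho R_1)R_1)$, and we integrate from $0$.
\end{proof}

As a first application, let $y=\chi_x(D_\rho w)$ with $|w|\le10R$, and take $\Phi(z)=(D_\rho w)^{-1}\cdot\chi_x^{-1}\chi_y(z)$. Then $\lambda=1$. By (H1), the lemma applies with an orthogonal matrix $A=O$ and with $\delta=O((\rho R)^\beta)$. Thus
\begin{equation}\label{e:charts}
D_\rho^{-1}\chi_x^{-1}\chi_yD_\rho(z)=w\cdot L_Oz+O(\rho^\beta R_1^{C_d})\quad\text{in $C^1$ on }\{|z|\le R_1\}.
\end{equation}
A change of variables moves the error onto the smooth function $G$, and gives
\begin{equation}\label{e:base}
\langle\psi,G\rangle_{y,\rho}=\int\psi_{x,\rho}(w\cdot L_Oz)\,G(z)\,dz+O(\rho^\sigma\|\psi\|_\infty).
\end{equation}

\begin{lemma}\label{l:stable}
Let $\bar\psi(u,t)$ be the average of $\psi_{x,\rho}(s,u,t)$ over $|s|\le1$. Then
\[
\langle\psi,G\rangle_{x,\rho}\approx\int\bar\psi(u,t)\,G(s,u,t)\,dz .
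\]
In particular, up to $\approx$, the left side depends on $G$ only through $\int G\,ds$.
\end{lemma}

\begin{proof}
In the rescaled chart, on $|z|\le10R_1$, the stable leaves are graphs $s\mapsto(u(s),t(s))$. By (H1), $|du/ds|=O((\rho R_1)^\beta)$. The leaves are tangent to $\xi$, so $dt=s\cdot du$ on them. Hence the holonomy between two slices $\{s=s_1\}$ and $\{s=s_2\}$ moves $(u,t)$ by $O(\rho^\beta R_1^3)$. Its Jacobian is $1+O((\rho R_1)^\beta)$ by (H2), and it changes $\psi_{x,\rho}$ by $O((\rho R_1)^\beta\|\psi\|_s)$. So after cutting off $G$ we may replace $\psi_{x,\rho}(s_1,\cdot)$ by $\psi_{x,\rho}(s_2,\cdot)$ in $\int\psi_{x,\rho}(s_1,\cdot)G(s_1,\cdot)$, with error $O(\rho^\beta R_1^{C_d}\|\psi\|_s)$. Integrate over $s_1$ and average over $|s_2|\le1$.
\end{proof}

\medskip\noindent{\bfseries The gain from averaging.}
Let $a$ be an even Schwartz function on $\R$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $b=(ta)'$, so that $\hat b$ is supported in $1\le|\omega|\le2$. Let $\N_\Sigma$ be the centered Gaussian density on $\R^d$ with covariance $\Sigma$, and let $\N=\N_I$. For a field of covariances $\Sigma(x)$ on $E^u_n(x)$, written in the adapted frame, define
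\[
G_\Sigma=\N(s)\N_\Sigma(u)b(t),\qquad c^\Sigma_\psi(x,\rho)=\langle\psi,G_{\Sigma(x)}\rangle_{x,\rho},\qquad c_\psi=c^I_\psi .
\]
The number $c_\psi(x,\rho)$ measures the oscillation of $\psi$ transverse to $\xi$ at scale $\rho^2$, after averaging along $E^u$ at scale $\rho$. Averaging over a longer unstable disk makes it smaller in the mean:

\begin{lemma}\label{l:gain}
Let $p\ge2$ and $K\ge4$, and let $\Sigma\ge KI$ be a $\beta$-H\"older field of covariances. Then
\[
\|c^\Sigma_\psi(\cdot,\rho)\|_{L^p(m)}\le C_0K^{-d/(2p)}\|c_\psi(\cdot,\rho)\|_{L^p(m)}+C_\Sigma\,\rho^\sigma\|\psi\|_s .
\]
Here $C_0$ depends only on $d$, while $C_\Sigma$ may depend on the H\"older norm of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\B(r)=\{|s|\le r,\ |u|\le rR,\ |t|\le rR\}$ and $\B_x(r)=\chi_xD_\rho\B(r)$. Fix $x$ and write $\Sigma$ for $\Sigma(x)$. Let $y=\chi_x(D_\rho w)$ with $w=(s,u,t)\in\B(2)$. We have $O\Sigma(y)O^T=\Sigma+O((\rho R)^\beta)$, so \eqref{e:base} and Lemma~\ref{l:stable} give
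\[
c^\Sigma_\psi(y,\rho)\approx T_{\Sigma,s}\bar\psi(u,t):=\int\bar\psi(u+u',\,t+t'+s\cdot u')\,\N_\Sigma(u')b(t')\,du'dt'.
\]
The same holds with $I$ in place of $\Sigma$. In variables $(\zeta,\omega)$ dual to $(u,t)$, the operator $T_{\Sigma,s}$ is the Fourier multiplier $\exp(-\frac12\langle\Sigma\zeta_s,\zeta_s\rangle)\hat b(\omega)$, where $\zeta_s=\zeta+\omega s$.

Take a smooth $\phi$ supported in $\frac12\le|\omega|\le3$ and equal to $1$ on the support of $\hat b$. For $|s|,|s'|\le1$ we have $T_{\Sigma,s}=V_{s,s'}T_{I,s'}$, where $V_{s,s'}$ is the multiplier
\[
\exp\big(-\tfrac12\langle(\Sigma-2I)\zeta_s,\zeta_s\rangle\big)\cdot\Big[\phi(\omega)\exp\big(-|\zeta_s|^2+\tfrac12|\zeta_{s'}|^2\big)\Big].
\]
The first factor is the Fourier transform of a probability measure. The bracket lies in a bounded set of Schwartz functions that does not depend on $\Sigma$. Fix $s'$ and regard $V$ as an operator from functions of $(u,t)$ to functions of $(s,u,t)$ with $|s|\le1$. By what was just said, its $L^\infty$ norm is bounded by a dimensional constant. Its $L^2$ norm is $O(K^{-d/4})$, by Plancherel's theorem and the bound
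\[
\int\exp\big(-(K-2)|\zeta+\omega s|^2\big)\,ds\le CK^{-d/2}\qquad(|\omega|\ge\tfrac12).
\]
By the Riesz--Thorin theorem, its $L^p$ norm is at most $CK^{-d/(2p)}$.

Apply this to the restriction of $T_{I,s'}\bar\psi$ to $\{|u|,|t|\le2R\}$. The rest of $T_{I,s'}\bar\psi$ contributes at most $C_\Sigma\|\psi\|_\infty/R$ on $\B(1)$, since the kernel of $V_{s,s'}$ has first moment at most $C_\Sigma$. Averaging over $s'$, we obtain
\begin{equation}\label{e:local}
\int_{\B_x(1)}|c^\Sigma_\psi|^p\,dm\le C^pK^{-d/2}\int_{\B_x(2)}|c_\psi|^p\,dm+(C_\Sigma\rho^\sigma\|\psi\|_s)^p\,m(\B_x(1)),
\end{equation}
with $C$ depending only on $d$.

It remains to integrate over $x$. If $w\in\B(r)$ with $r\in\{\frac14,2\}$, then $w^{-1}=(-s,-u,s\cdot u-t)\in\B(3r)$. The map in \eqref{e:charts} vanishes at a point within $o(1)$ of $L_O^{-1}w^{-1}$. So for small $\rho$, $y\in\B_x(r)$ implies $x\in\B_y(4r)$. Therefore
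\[
m\{x:y\in\B_x(1)\}\ge m(\B_y(\tfrac14)),\qquad m\{x:y\in\B_x(2)\}\le m(\B_y(8)).
\]
Since $m(\B_y(r))$ is $r^{2d+1}$ times a number independent of $y$ and $r$, the lemma follows from \eqref{e:local} and Fubini's theorem.
\end{proof}

\medskip\noindent{\bfseries A conformally invariant norm.}
Fix $p>(2d+3)/\sigma$. For a number $\iota\in(0,1]$ to be chosen, let
\[
\|\psi\|_*^p=\int_0^1\int_M|c_\psi(x,\rho)|^p\,\frac{dm(x)}{\rho^{2d+2+\iota}}\,\frac{d\rho}\rho .
\]
This depends on the time $n$, which will be clear from the context. By the choice of $p$, an error $O(\rho^\sigma)$ in $c_\psi$ contributes $O(1)$ to $\|\psi\|_*$. Since $\int b=0$, we have $|c_\psi|\le C\rho\|\psi\|_{\Lip}$, so $\|\psi\|_*\le C\|\psi\|_{\Lip}$.

\begin{lemma}\label{l:LY}
One can choose $\iota>0$ and $\theta_1<1$ so that for all Lipschitz $\psi$ and all $n\le j$,
\[
\|\psi_n\|_s+\|\psi_n\|_*\le C\big(\|\psi\|_\infty+\theta_1^{j-n}\Lip(\psi)\big).
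\]
\end{lemma}

\begin{proof}
Stable leaves contract, so $\|\psi_n\|_s\le\|\psi\|_\infty+C\theta^{j-n}\Lip(\psi)$.

Let $F=F_{n+N,n}$, with conformal factor $\lambda$, and let $h$ be a function at time $n+N$. Put $y=Fx$ and $\rho'=\sqrt{\lambda(x)}\,\rho$, and let $A$ be as in \eqref{e:block}. The field $\Sigma(y)=AA^T$ is $\beta$-H\"older, with norm depending on $N$, and $\Sigma\ge KI$ with $K=\theta^{-2N}/C$. Apply Lemma~\ref{l:blowup} to $\chi_y^{-1}F\chi_x$. With constants that depend on $N$,
\[
c_{h\circ F}(x,\rho)\approx\langle h,G_I\circ L_A^{-1}\rangle_{y,\rho'}\approx c^\Sigma_h(y,\rho').
\]
The second step is Lemma~\ref{l:stable}: both test functions have $s$-integral $\N_\Sigma(u)b(t)$.

The Jacobian of $F$ is $\lambda^{d+1}$, and therefore
\[
\frac{dm(x)}{\rho^{2d+2+\iota}}\,\frac{d\rho}{\rho}=\lambda(x)^{\iota/2}\,\frac{dm(y)}{(\rho')^{2d+2+\iota}}\,\frac{d\rho'}{\rho'} .
\]
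For $\iota=0$ the conformal factor drops out altogether; this is the reason for the exponent $2d+2$. First fix $N$ so that $C_0K^{-d/(2p)}\le\frac14$. Then fix $\iota$ so small that $\lambda^{\iota/2}\le2$ for all $n$ and $x$. The range $\rho'>1$ contributes $O(\|h\|_\infty)$, so Lemma~\ref{l:gain} yields
\[
\|h\circ F\|_*\le\tfrac12\|h\|_*+C\|h\|_s .
\]
Iterate this until fewer than $N$ steps remain before time $j$. At that point use $\|\cdot\|_*\le C\|\cdot\|_{\Lip}$.
\end{proof}

The small excess $\iota$ makes the norm control integrals over individual unstable disks. Let
\[
P=\N(s)\N(u)a(t),\qquad S_\rho\psi(x)=\langle\psi,P\rangle_{x,\rho}.
\]
As $\int P=1$, we have $S_\rho\psi\to\psi$ uniformly as $\rho\to0$ when $\psi$ is continuous. If $\dist(x,y)\le r^3$, then $y=\chi_x(D_rw)$ with $|w|\le Cr$. So by \eqref{e:base},
\begin{equation}\label{e:Sosc}
|S_r\psi(x)-S_r\psi(y)|\le Cr^\sigma\|\psi\|_\infty\qquad\text{when }\dist(x,y)\le r^3 .
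\end{equation}

\begin{lemma}\label{l:trace}
There is $\gamma_1\in(0,\sigma]$ such that for continuous $\psi$, standard $\ell=g\,m^u$ and $r\le1$,
\[
|\ell(\psi)-\ell(S_r\psi)|\le Cr^{\gamma_1}\|g\|_{C^\beta}\big(\|\psi\|_s+\|\psi\|_*\big).
\]
\end{lemma}

\begin{proof}
Normalize so that $\|g\|_{C^\beta}\le1$ and $\|\psi\|_s+\|\psi\|_*\le1$. Differentiating in the unscaled chart gives
\begin{equation}\label{e:deriv}
-\rho\,\partial_\rho S_\rho\psi(x)=\langle\psi,\Div_s(sP)\rangle_{x,\rho}+\langle\psi,\Div_u(uP)\rangle_{x,\rho}+2c_\psi(x,\rho).
\end{equation}
We integrate each term against $\ell$ and against $d\rho/\rho$ on $(0,r)$. The first term is $O(\rho^\sigma)$ by Lemma~\ref{l:stable}.

Call the second term $h(x)$; it is bounded. Since $g$ is H\"older, $\ell(h)$ changes by $O((\rho R)^\beta)$ when $h$ is replaced by its averages over leaf balls of radius $\rho R$. The leaves are $C^2$ and tangent to $\xi$. So in the rescaled chart at its center, such a ball consists of points $(0,v,0)+O(\rho R^3)$, where $v$ is uniformly distributed in $\{|v|\le R\}$ up to an error $O(\rho R)$ in total variation. By \eqref{e:base}, the average of $h$ is $\langle\psi,G\rangle_{x,\rho}+O(\rho^\sigma)$, where $G$ is the convolution in $u$ of $\Div_u(uP)$ with the uniform density on $\{|v|\le R\}$. Moving the derivative onto this density gives $\|G\|_{L^1}=O(1/R)$. Thus $\ell(h)=O(\rho^\sigma)$.

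For the third term, suppose $|c_\psi(x,\rho)|=\kappa$. By \eqref{e:base}, the value of $c_\psi$ at $\chi_x(D_\rho w)$ differs from its value at $x$ by $O(|w|+\rho^\sigma)$. So either $\kappa\le C\rho^\sigma$, or $|c_\psi(\cdot,\rho)|\ge\kappa/2$ on a set of measure at least $\kappa^{2d+1}\rho^{2d+2}/C$. With $p'=p+2d+1$, this means
\[
\sup_x|c_\psi(x,\rho)|\le C\rho^\sigma+C\rho^{\iota/p'}\Big(\rho^{-2d-2-\iota}\int|c_\psi(\cdot,\rho)|^p\,dm\Big)^{1/p'}.
\]
By H\"older's inequality, the integral of the right side over $(0,r)$ is $O(r^\sigma+r^{\iota/p'})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
Suppose $\|\psi\|_\infty+\theta_1^{j-n}\Lip(\psi)\le1$. By \eqref{e:Sosc}, $S_r\psi_n$ is uniformly within $Cr^\sigma$ of a function of Lipschitz norm at most $Cr^{-3}$. Lemmas~\ref{l:LY} and~\ref{l:trace}, together with \eqref{e:Alip}, give
\[
|\A_n\psi_n(x)-\A_n\psi_n(y)|\le C\big(r^{\gamma_1}+r^{-3}\dist(x,y)^\beta\big).
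\]
Choose $r=\dist(x,y)^{\beta/4}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{mt:main}]
Clearly (c)$\Rightarrow$(b), so only (b)$\Rightarrow$(a) is left. If (a) fails, there is $\varepsilon>0$ such that for every $T$ some unit disks, centered at points $x,x'$ at a time $n$, have images at least $\varepsilon$ apart at time $j=n+T$. Take $\psi:M\to[0,1]$ with $\Lip(\psi)\le1/\varepsilon$, equal to $0$ on one image and to $1$ on the other. Then $|\Psi_n(x)-\Psi_n(x')|=1$.

For large $T$, Lemmas~\ref{l:LY} and~\ref{l:trace} bound this difference by $Cr^{\gamma_1}+\osc S_r\psi_n$. Up to an error $O(r)$, each value of $S_r\psi_n$ is the integral of $\psi_n$ against a function of integral $1$ and Lipschitz norm at most $C(r)$. Hence $1\le Cr^{\gamma_1}+C(r)\Theta(T)$. Taking $r$ small and then $T$ large contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:slow}]
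Hyperbolicity follows from the usual cone argument for slowly varying sequences; compare \cite{St}. Cover $\mathcal K$ by finitely many $C^1$-open sets, on each of which the maps share strictly invariant stable and unstable cone fields in $\xi$. For small $\delta$, the sequence stays very close to a single $f\in\mathcal K$ throughout any time window of a prescribed long length. During such a window the cones collapse toward the bundles of $f$, so one may pass to the cone fields of any other set containing $f$. This gives hyperbolicity with constants $\Gamma',\theta'$ independent of $\delta$. The invariant subspaces are limits of images of Lagrangian subspaces, so they are Lagrangian.

Let $\varepsilon_0=\varepsilon_0(\Gamma',\theta')$. It suffices to find $T$ such that all the sequences with $\delta=1/T$ are $(\varepsilon_0,T)$-linking. If there is no such $T$, shift time so that the failures occur at $n=0$, and let $T\to\infty$. Along a subsequence, for each $n$ the maps $f_n$ converge in $C^1$ to one and the same $f\in\mathcal K$. The two disks converge to unit unstable disks of $f$, whose images stay $\varepsilon_0$ apart forever. But $f$ is linking.
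\end{proof}

\section{Light rays in time-dependent dispersing media}\label{s:light}

\subsection{Statement of results}

Let $Q$ be a closed connected manifold of dimension $d+1\ge2$. A \emph{medium} is a smooth family of metrics $g_t$, $t\in\R$, that are uniformly equivalent to $g_0$ and have bounded derivatives in $(t,q)$ up to order three. The Hamiltonian flow of Example~\ref{ex:light} preserves the form $p\cdot dq$. It therefore induces contact maps $\Phi_{t,t_0}$ of $M=S^*Q$, which we equip with $\alpha=p\cdot dq/|p|_{g_0}$.

Rays are the null geodesics of the Lorentz metric $-dt^2+g_t$. Let $\mathbf R$ be its curvature tensor, with the sign convention in which $\langle\mathbf R(Y,v)v,Y\rangle$ is the sectional curvature of $g_t$ when $g_t$ is constant in time and $Y,v$ are orthonormal.

\begin{definition}
The medium is \emph{dispersing} if there is $\kappa>0$ such that
\begin{equation}\label{e:disp}
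\big\langle\mathbf R(Y,\partial_t+v)(\partial_t+v),Y\big\rangle\le-\kappa
\end{equation}
for all $(t,q)$ and all $g_t$-orthonormal $v,Y\in T_qQ$.
\end{definition}

By the Gauss--Codazzi equations, the left side of \eqref{e:disp} differs from the sectional curvature of $g_t$ by at most a universal multiple of $|\dot g|^2+|\nabla\dot g|+|\ddot g|$. So metrics of curvature at most $-1$ may be deformed at a speed of order one, for all time and with no recurrence of any kind.

\subsubsection{Arbitrary time dependence}

\begin{mtheorem}\label{mt:light}
For every dispersing medium there are $C$ and $\Lambda<1$ such that for all $t\ge t_0$, all Lipschitz probability densities $\varphi,\varphi'$ and all Lipschitz $\psi$ on $S^*Q$,
\[
\Big|\int\psi\circ\Phi_{t,t_0}\,(\varphi-\varphi')\,dm\Big|\le C\Lambda^{t-t_0}\|\varphi-\varphi'\|_{\Lip}\|\psi\|_{\Lip}.
\]
\end{mtheorem}

No mixing hypothesis is needed, and nothing is assumed about the topology of $Q$.

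\subsubsection{Periodic time dependence}

Write $E(t)=|p(t)|_{g_t}$ for the energy of a ray.

\begin{mtheorem}\label{mt:periodic}
Let the medium be dispersing and periodic in time. Then the period map has an invariant probability measure $\mu$ to which all Lipschitz densities converge exponentially fast, and with respect to which $m$-almost every orbit equidistributes. Exactly one of the following holds:
\begin{enumerate}[\rm(i)]
\item there is $C$ such that $C^{-1}\le E(t)/E(0)\le C$ for all rays and all $t$;
\item there is $\mathfrak r>0$ such that $t^{-1}\log E(t)\to\mathfrak r$ as $t\to\infty$ for $m$-almost every ray.
\end{enumerate}
\end{mtheorem}

\begin{remark}
Thus one ray of unbounded energy forces almost all rays to accelerate exponentially. This happens under arbitrarily weak driving. Let $g$ be negatively curved, and let $x$ be arclength on a shortest closed geodesic, of length $l$. Take $g_t=(1+\varepsilon B)^2g$, where $B(t,q)$ is $l$-periodic in $t$, equals $\cos(2\pi(x-t)/l)$ on the geodesic, and has zero normal derivative there. The zeros of the cosine travel along rays, and on these $\dot E/E=\pm2\pi\varepsilon/l$. For exponential Fermi acceleration in particular billiards, see \cite{KZ} and the references there.
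\end{remark}

\subsection{Proof for arbitrary media}

We apply Theorem~\ref{mt:main} to $f_n=\Phi_{n,n-1}$. The maps $\Phi_{t,t_0}$ with $|t-t_0|\le1$ are uniformly $C^2$, so it is enough to consider integer times. From here on, constants may depend on the medium. There are three steps.

\smallskip\noindent\emph{Step 1.} Wave fronts remain convex, so the sequence is hyperbolic.

\smallskip\noindent\emph{Step 2.} On the universal cover, each front sweeps out space exactly once, and the geometry is Gromov hyperbolic.

\smallskip\noindent\emph{Step 3.} Two fronts arriving from different points at infinity keep intersecting forever, and this gives linking. For a related uniqueness statement for single maps, see \cite{GM}.

\medskip\noindent{\bfseries Step 1.}
Consider a ray with velocity $v$, and put $h=\frac12\dot g(v,v)$, so that $\dot E=-hE$. A vector in $\xi$ corresponds to a variation of rays whose displacement $Y(t)$ at equal times is orthogonal to $v$. The Jacobi equation modulo $\partial_t+v$ is written in an affine parameter, with respect to which $t$ has derivative $E$. In the parameter $t$ it becomes
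\[
Y''-hY'+\mathcal RY=0 .
\]
Here primes denote the induced metric covariant derivative on $v^\perp$, and $\mathcal R$ is the bounded symmetric operator whose quadratic form appears in \eqref{e:disp}. The norm on $\xi$ is uniformly equivalent to $|Y|+|Y'|$, and $d\alpha|\xi$ is a multiple of the Wronskian.

Lagrangian subspaces $Y'=UY$, with $U$ symmetric, evolve by $U'=-U^2+hU-\mathcal R$. Since $h$ and $\mathcal R$ are bounded and $-\mathcal R\ge\kappa$, the set $a\le U\le1/a$ is forward invariant for small $a>0$. Likewise $-1/a\le U\le-a$ is backward invariant. Taking limits, we obtain along each ray a solution in each of these sets, defined for all time. Their graphs $E^u$ and $E^s$ are Lagrangian and uniformly transverse. On the first, $|Y|$ grows at rate at least $a$; on the second, it decays at rate at least $a$. These growth properties determine the two subspaces, which are therefore invariant. So the sequence is hyperbolic.

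The same comparison applies to the rays leaving an event $(t_0,q_0)$, for which $U\sim1/(t-t_0)$. For them $U$ is finite and at least $a$ for all $t>t_0$, and $U\le C$ for $t\ge t_0+1$. The time-reversed statement holds for the rays arriving at an event.

\medskip\noindent{\bfseries Step 2.}
Let $X$ be the universal cover of $Q$, with the distance given by $g_0$. A \emph{front} is one of the following families of rays in $X$:
\begin{itemize}
\item a lift of a complete unstable leaf, followed for all $t\in\R$;
\item a \emph{future cone}, consisting of all rays leaving an event $(t_0,q_0)$, followed for $t>t_0$;
\item a \emph{past cone}, consisting of all rays arriving at $(t_0,q_0)$, followed for $t<t_0$.
\end{itemize}

\begin{lemma}\label{l:fronts}
\begin{enumerate}[\rm(1)]
\item Each point $q\in X$, other than the vertex of a cone, lies on exactly one ray of a given front, at exactly one time $\tau(q)$. The function $\tau$ is uniformly Lipschitz, and $X$ is homeomorphic to $\R^{d+1}$.
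\item Two rays of a front that are within distance $D$ at time $t$ are joined, inside the front, by a curve whose length in $S^*X$ at time $t$ is at most $C(D)$. For cones we assume that $|t-t_0|$ is large compared with $D$.
\item Let $\tau$ belong to a future cone, and let $q(\cdot)$ be any ray. If $\tau(q(t))<t$ at one time, then this holds at all later times.
\item Rays are uniform quasi-geodesics, and $X$ is Gromov hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the map that sends a ray of the front and a time $t$ to the position of that ray at that time. By Step~1, $Y\ne0$ for nonzero tangent vectors to the front. So the map is a local diffeomorphism, and it pulls $g_t$ back to $dt^2+|Y|^2$. For a cone we use polar coordinates on $\R^{d+1}$; the map is then a $C^1$ local diffeomorphism at the vertex as well.

The pulled-back metric is complete. Indeed, $t$ is bounded along any curve of finite length. For a cone this confines the curve to a compact set. For a leaf, the metrics $|Y|^2$ are complete, and they are uniformly equivalent over bounded time intervals. Hence the map is a covering of $X$, and so a diffeomorphism. Moreover $d\tau$ has norm $1$ in the metric $g_{\tau(q)}$, so $\tau$ is uniformly Lipschitz. At the vertex of a cone we set $\tau=t_0$.

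(2) Lift a path of length at most $D$ by this diffeomorphism. The time coordinate varies by at most $CD$ along the lift. Now slide each of its points along its ray to time $t$.

(3) Let $\delta(t)=t-\tau(q(t))$. The ray has unit speed for $g_t$, and $d\tau$ has unit norm for $g_{t-\delta}$. So $\delta'\ge-C|\delta|$ almost everywhere, and positivity persists by Gronwall's inequality.

(4) Every ray lies in a front, so (1) gives $C^{-1}|t-t'|\le\dist(q(t),q(t'))\le C|t-t'|$. Given a smooth loop in $X$, join each of its points $q$ to the vertex of a future cone by the ray that reaches $q$. The variation field of this family satisfies $|Y(t)|\le e^{-a(\tau(q)-t)}|Y(\tau(q))|$, and $Y(\tau(q))$ is a component of the velocity of the loop. The disk swept out therefore has area at most $C$ times the length of the loop. For the universal cover of a closed manifold, such a linear isoperimetric inequality implies hyperbolicity \cite{Gr}.
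\end{proof}

\medskip\noindent{\bfseries Step 3.}
We use the Morse lemma and the thinness of ideal triangles; see \cite[Chapter III.H]{BH}. Since $X$ has one end, the deck group is non-elementary and has no global fixed point in $\partial X$.

Let $W,W'$ be unit unstable disks at a common time. Relabel time so that this time is $-T_0$, with $T_0$ a large integer to be chosen. No constant below depends on $W$, $W'$ or $T_0$.

Lift the central rays of the disks to rays $c,c'$ in $X$, with $o=c(0)$ and $c'(0)$ in a fixed compact set. By compactness of $\partial X$, there is a finite set of deck transformations such that every boundary point is moved a definite visual distance by one of them. After applying one of them to $c'$ if necessary, $c(-\infty)$ and $c'(-\infty)$ are a definite visual distance apart. Then the half-rays $c((-\infty,0])$ and $c'((-\infty,0])$, joined by a bounded segment, form a uniform bi-infinite quasi-geodesic $\Upsilon$.

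Let $\tau,\tau'$ be the time functions of the unstable leaves containing $c,c'$. All rays of the first leaf come from $c(-\infty)$, and all rays of the second come from $c'(-\infty)$. For $L\ge0$, the ray of the second leaf that reaches $c(-L)$ passes within $C$ of $o$ on its way, by the Morse lemma. Since $\tau'$ is Lipschitz and $\tau'(c'(0))=0$, this gives the first of the two symmetric inequalities
\begin{equation}\label{e:late}
\tau'(c(-L))\ge-C,\qquad\tau(c'(-L))\ge-C.
\end{equation}
So for large $L$, the function $\tau-\tau'$ is negative at $c(-L)$ and positive at $c'(-L)$. Because $X$ has one end, the zero set of $\tau-\tau'$ is unbounded.

Let $z$ be a zero, and put $t_1=\tau(z)=\tau'(z)$. Let $e,e'$ be the rays of the two leaves that meet at $z$ at time $t_1$. We claim that
\begin{equation}\label{e:near}
\dist(e(0),o)\le C,\qquad\dist(e'(0),o)\le C .
\end{equation}
The triangle with sides $\Upsilon$, $e((-\infty,t_1])$ and $e'((-\infty,t_1])$ is thin. So there are times $t,t'\le t_1$ such that $e(t)$ and $e'(t')$ lie within $C$ of one point of $\Upsilon$. By symmetry we may take this point to be $c(-L)$ with $L\ge0$. Then $t\le-L+C$, while $t'\ge-C$ by \eqref{e:late}.

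Let $\tau_+$ be the time function of the future cone of $(t,e(t))$. We have $\tau_+(e'(t'))\le t+C$. If $L$ were large, this would be less than $t'$, and Lemma~\ref{l:fronts}(3) would give $\tau_+(z)<t_1$. But $e$ belongs to this cone, so $\tau_+(z)=t_1$. Hence $L\le C$. Since $\tau$ and $\tau'$ are Lipschitz, it follows that $|t|,|t'|\le C$, and \eqref{e:near} is proved. In particular $t_1\ge-C$, and $t_1\to\infty$ as $z\to\infty$.

By \eqref{e:near} and Lemma~\ref{l:fronts}(2), at time $0$ the ray $e$ is at bounded leaf distance from $c$, and $e'$ is at bounded leaf distance from $c'$. Fix $T_0$ so large that this forces $e\in W$ and $e'\in W'$ at time $-T_0$.

Both rays also belong to the past cone of $(t_1,z)$. For large $t_1$, Lemma~\ref{l:fronts}(2) joins them inside this cone by a curve of bounded length at time $0$. By Step~1, the length of this curve at time $k\in[0,t_1-1]$ is at most $Ce^{-ak}$. Since $t_1$ can be taken arbitrarily large,
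\[
\dist(F_{k,-T_0}W,\,F_{k,-T_0}W')\le Ce^{-ak}\qquad\text{for all }k\ge0 .
\]
The sequence is linking, and Theorem~\ref{mt:light} follows. \hfill$\blacksquare$

\subsection{Proof for periodic media}

\begin{proof}[Proof of Theorem~\ref{mt:periodic}]
Rescale time and length so that the period is $1$. Let $f=\Phi_{1,0}$, let $\lambda_n$ be the conformal factor of $f^n$, and let $\bar m=m/m(M)$. Then $E(n)/E(0)=1/\lambda_n$.

The measure $f_*\bar m$ has a Lipschitz density. So Theorem~\ref{mt:light} shows that $f^n_*\bar m$ converges exponentially fast, on Lipschitz observables, to an invariant probability $\mu$. The same theorem gives convergence to $\mu$ for all other Lipschitz densities.

Let $\psi$ be Lipschitz with $\mu(\psi)=0$. By Lemma~\ref{l:replace},
\[
\int\psi\circ f^n\cdot\psi\circ f^{n+k}\,d\bar m=\int\A_n(\psi\cdot\psi\circ f^k)\circ f^n\,d\bar m+O(\theta^{\beta n}).
\]
The measures $\psi\,\ell_{n,x}$ are standard, with bounded norm. Subtracting a multiple of $\bar m$ and using \eqref{e:regular}, we see that the integrand on the right is $O(\Lambda^k)$. So the second moment of $\sum_{n<N}\psi\circ f^n$ is $O(N)$. Chebyshev's inequality and the Borel--Cantelli lemma, applied along square values of $N$, give equidistribution for $m$-almost every orbit. In particular,
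\[
t^{-1}\log E(t)\to\mathfrak r:=-\mu(\log\lambda_1)\qquad m\text{-almost everywhere}.
\]

As in Ruelle's argument for positivity of entropy production \cite{Ru}, consider the relative entropy of $f^n_*\bar m$ with respect to $\bar m$. It is nonnegative, and by exponential convergence it equals
\[
-(d+1)\int\log\lambda_n\,d\bar m=(d+1)\,\mathfrak r\,n+O(1).
\]
Thus $\mathfrak r\ge0$. It remains to show that $\mathfrak r=0$ implies (i).

If $\mathfrak r=0$, the relative entropies are bounded, so $\mu=\varrho\,\bar m$ for some $\varrho\in L^1$. The time-reversed medium is also dispersing. Apply Theorem~\ref{mt:light} to it and approximate $\varrho$ in $L^1$ by Lipschitz densities. This shows that $f^{-n}_*\bar m\to\mu$ as well. By the theorem of Pesin and Sinai \cite{PeS}, an invariant limit of forward images of volume has conditional densities proportional to $\Delta_n(x,\cdot)$ on unstable leaves. We apply this to both $f$ and $f^{-1}$, and compare with (H2). Outside a null set, on each local stable or unstable leaf, $\log\varrho$ is either identically $-\infty$ or $\beta$-H\"older with a uniform constant.

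For $K\in\R$ put $h_K=\min(1,\max(0,\log\varrho-K))$. The proof of Lemma~\ref{l:stable} integrates over pairs of slices, so it is unaffected by null sets. It gives $\langle h_K,\partial_{s_i}G\rangle_{x,\rho}=O(\rho^\sigma)$ for Schwartz $G$, uniformly in $x$ and $K$. The change of variables $(s,u,t)\mapsto(-u,s,t-s\cdot u)$ preserves $\alpha_0$, commutes with $D_\rho$, and exchanges the roles of the two foliations. So the same bound holds with $\partial_{s_i}$ replaced by $U_i=\partial_{u_i}+s_i\partial_t$. Since
\[
\partial_t=\partial_{s_1}U_1-U_1\partial_{s_1},\qquad\partial_{u_i}G=U_iG-\partial_t(s_iG),
\]
all three terms in \eqref{e:deriv} are $O(\rho^\sigma)$ for $\psi=h_K$.

Hence $S_\rho h_K$ converges uniformly, at rate $\rho^\sigma$. The limit is $h_K$ almost everywhere, by Lebesgue's differentiation theorem for the Carnot--Carath\'eodory metric, which is doubling. By \eqref{e:Sosc}, there is a radius independent of $K$ such that the essential oscillation of $h_K$ on every ball of this radius is less than $1$. As $K$ is arbitrary and $M$ is connected, $\log\varrho$ is essentially bounded. Therefore $\lambda_n^{d+1}=\varrho/\varrho\circ f^n$ is bounded above and away from zero almost everywhere, uniformly in $n\in\Z$. By continuity of $\lambda_n$ the bounds hold everywhere, which is (i).
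\end{proof}

\end{document}
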